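\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Fav}{Fav}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand\epsilon{{\varepsilon}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
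\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\title[Vitushkin's conjecture and packing measure]{Vitushkin's conjecture for projections carried by sets of finite packing measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The open half of Vitushkin's conjecture states that a compact planar set of positive Favard length has positive analytic capacity. We prove this when, in a set of directions of positive measure, a projection of positive length is produced by a subset of $\sigma$-finite packing measure. The subset may depend on the direction in an arbitrary way. Under uniform bounds on the subsets, a set of directions of measure $\delta$ gives analytic capacity at least a constant times $\delta^{1/2+\epsilon}$, and the exponent $1/2$ is sharp. The lower bounds hold in every dimension and codimension for the capacities associated with the Riesz transforms.
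\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Favard length and analytic capacity}

Let $\proj_\theta$ be the orthogonal projection of the plane onto the line with angle $\theta$. The \emph{Favard length} and the \emph{analytic capacity} of a compact set $E\subset\C$ are
\[
\Fav(E)=\int_0^\pi \cH^1(\proj_\theta E)\,d\theta,
\qquad
\gamma(E)=\sup|f'(\infty)|,
\]
where $f$ ranges over the analytic functions on $\C\setminus E$ that are bounded by $1$. The sets with $\gamma(E)=0$ are exactly the removable sets for bounded analytic functions; see \cite{tolsa}.

Vitushkin conjectured that $\Fav$ and $\gamma$ have the same null sets. This is true for sets of finite length, by the Besicovitch projection theorem and the theorems of Calder\'on \cite{calderon} and David \cite{david}. It is false in general, as Mattila \cite{mattila1986} showed. Sets with $\Fav(E)=0$ and $\gamma(E)>0$ were found by Jones and Murai \cite{jones-murai} and by Joyce and M\"orters \cite{joyce-morters}. Chang, D\k{a}browski and Del Nin \cite{cdd} recently obtained simple random examples. The remaining implication
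\begin{equation}\label{eq:vit}
\Fav(E)>0\quad\implies\quad\gamma(E)>0
\end{equation}
is open.

The partial results closest to ours are the following. Chang and Tolsa \cite{ct} proved that $\gamma(E)>0$ if $E$ supports a nonzero measure $\mu$ with $\int_I\|\proj_\theta\mu\|_2^2\,d\theta<\infty$ for an interval $I$. D\k{a}browski and Villa \cite{dv}, building on work of Orponen \cite{orponen}, treated sets that have large projections in an interval of directions at every location and scale. D\k{a}browski \cite{dabrowski} dealt with arbitrary measurable sets of directions, and showed that an Ahlfors regular planar set with large Favard length contains a big piece of a Lipschitz graph. For the random Cantor sets of \cite{cdd}, the implication \eqref{eq:vit} holds almost surely. For the $N$th generation $K_N$ of the four corner Cantor set, Marshall and Uriarte-Tuero \cite{mut} proved $\Fav(K_N)\lesssim(\log N)^{C}/N$, whereas $\gamma(K_N)\approx N^{-1/2}$ by \cite{mtv}.

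\subsection{Subsets that depend on the direction}

One difficulty in \eqref{eq:vit}, illustrated by an example in \cite{ct}, is that different projections of $E$ may come from different parts of $E$. Suppose that $\gamma(E)=0$. By the theorems of Besicovitch and Calder\'on, each compact $F\subset E$ of finite length has null projections outside a null set of directions. This exceptional set depends on $F$, and there are uncountably many sets $F$.

\begin{problem}\label{prob:qual}
Can the exceptional set of directions be chosen independently of $F$?
\end{problem}

The corresponding quantitative question is the following.

\begin{problem}\label{prob:quant}
Suppose that for each $\theta$ in a set $G$ there is a set $F_\theta\subset E$ of bounded size whose projection in the direction $\theta$ is large. How small can $\gamma(E)$ be in terms of the measure of $G$?
\end{problem}

We answer both questions, the second up to an $\epsilon$ in the exponent, when size is measured by packings. Let $0<n<d$ be integers. For a bounded set $F\subset\R^d$ put
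\[
\cP(F)=\sup\Big\{\sum_i r_i^n : \text{the open balls $B(x_i,r_i)$ are disjoint},\ x_i\in F,\ r_i\le1\Big\}.
\]
A set has $\sigma$-finite $n$-dimensional packing measure if and only if it is a countable union of bounded sets with $\cP<\infty$; see \cite[Chapter 5]{mattila-book} for packing measures. Rectifiable curves (for $n=1$) and bounded Ahlfors $n$-regular sets have $\cP<\infty$.

\subsection{New results}

Our first result concerns Problem \ref{prob:qual}.

\begin{theorem}\label{thm:qual}
Let $E\subset\C$ be compact. Suppose that for every $\theta$ in a set of positive measure there is a set $F_\theta\subset E$ of $\sigma$-finite $1$-dimensional packing measure with $\cH^1(\proj_\theta F_\theta)>0$. Then $\gamma(E)>0$.
\end{theorem}

No relation between the sets $F_\theta$ is assumed, and they may be purely unrectifiable. There is no condition on the size or regularity of $E$, or on the structure of the set of directions. The statement includes the known case of \eqref{eq:vit} in which $E$ has $\sigma$-finite length, since then one piece of a rectifiable curve serves for almost all $\theta$. It also gives \eqref{eq:vit} for every compact set whose visible part from almost every direction has $\sigma$-finite packing measure, because the visible part has the same projection as the whole set.

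We state the quantitative result in all dimensions. For compact $E\subset\R^d$, let
\[
\Gamma_{d,n}(E)=\sup|\langle S,1\rangle|,
\]
where $S$ ranges over the real distributions supported on $E$ with $\|S*(x/|x|^{n+1})\|_\infty\le1$. Then $\gamma\ge\Gamma_{2,1}$, and $\Gamma_{d,d-1}$ is the Lipschitz harmonic capacity. For $\alpha>0$, let $G_\alpha(E)$ be the set of $n$-planes $V$ through the origin for which there is a compact set $F\subset E$ with
\[
\cP(F)\le\alpha^{-1}\qquad\text{and}\qquad\cH^n(\proj_VF)\ge\alpha.
\]
Taking Hausdorff limits of the sets $F$ shows that $G_\alpha(E)$ is closed. We write $|G_\alpha(E)|$ for its invariant measure in the Grassmannian.

\begin{theorem}[Capacity in terms of the set of directions]\label{thm:main}
Let $0<n<d$ and $\alpha,\epsilon\in(0,1)$. Every compact set $E$ in the unit ball of $\R^d$ satisfies
\begin{equation}\label{eq:main}
\Gamma_{d,n}(E)\ge c\,|G_\alpha(E)|^{\frac12+\epsilon},
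\end{equation}
where $c=c(d,\alpha,\epsilon)>0$.
\end{theorem}

The conjectured inequality $\gamma(E)\gtrsim\Fav(E)$ would give only the exponent $1$ in \eqref{eq:main}. In the plane, $1/2$ cannot be replaced by a smaller number; see Section \ref{sec:examples}. A consequence of Theorem \ref{thm:main} is a Besicovitch--Federer theorem for removable sets with a single exceptional set of planes.

\begin{corollary}\label{cor:uniform}
Let $E\subset\R^d$ be compact with $\Gamma_{d,n}(E)=0$. Then for almost every $n$-plane $V$, every set $F\subset E$ of $\sigma$-finite $n$-dimensional packing measure satisfies $\cH^n(\proj_VF)=0$.
\end{corollary}

\begin{proof}
We may assume that $E$ lies in the unit ball. Suppose the conclusion fails for $V$. Then some $F\subset E$ with $\cP(F)<\infty$ has a projection of positive measure. Since $\cP(\overline F)=\cP(F)$, we get $V\in G_{1/k}(E)$ for some $k\geq 2$. All these sets are null by Theorem \ref{thm:main}.
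\end{proof}

Theorem \ref{thm:qual} follows from the case $d=2$, $n=1$.

\begin{remark}\label{rem:gap}
We do not prove \eqref{eq:vit} in full. What is missing is the passage from packings to coverings: if Theorem \ref{thm:main} held with $\cH^1(F)$ in place of $\cP(F)$, then \eqref{eq:vit} would follow. Indeed, for each $\theta$, every closed neighbourhood of $E$ contains a finite union of segments of bounded total length whose projection contains $\proj_\theta E$, and $\gamma$ is outer regular. Our proof uses compactness and gives no explicit dependence of $c$ on $\alpha$.
\end{remark}

Theorem \ref{thm:main} rests on a purely geometric estimate. For a measure $\sigma$ on $\R^d$, let
\[
\theta_\sigma(p,r)=\frac{\sigma(B(p,r))}{r^n},
\qquad
\beta_\sigma(p,r)^2=\inf_\Pi\frac1{r^n}\int_{B(p,r)}\Big(\frac{\dist(q,\Pi)}{r}\Big)^2d\sigma(q),
\]
where $\Pi$ ranges over the affine $n$-planes.

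\begin{theorem}[Square function estimate]\label{thm:beta}
In the setting of Theorem \ref{thm:main}, suppose that $|G_\alpha(E)|>0$. Then $E$ supports a measure $\sigma$ with $\sigma(E)\gtrsim1$, $\theta_\sigma\le1$, and
\begin{equation}\label{eq:beta}
\int\!\!\int_0^\infty\beta_\sigma(p,r)^2\,\theta_\sigma(p,r)^\epsilon\,\frac{dr}r\,d\sigma(p)\lesssim|G_\alpha(E)|^{-1-\epsilon}.
\end{equation}
The implied constants depend only on $d$, $\alpha$ and $\epsilon$.
\end{theorem}

We prove Theorem \ref{thm:beta} in Section \ref{sec:measure}, and deduce Theorem \ref{thm:main} in Section \ref{sec:capacity}.

\subsection{Outline of the argument}

A stopping time reduces Theorem \ref{thm:beta} to a counting statement, Proposition \ref{prop:steep}. It concerns a measure whose projections have bounded multiplicity in a set $G$ of directions, after a part depending on the direction is removed. A bounded projection is nearly constant at most locations and scales. However, when two distant pieces of the measure stop overlapping in the projection, one of them has an \emph{edge}, and other pieces must fill in the missing mass.

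We play two facts against each other. An edge persists at a scale $K$ times smaller, on a set of relative measure at least of order $1/K$ (Section \ref{sec:edges}). The directions in which nearby pieces can hide an edge lie close to a set of codimension one, so on zooming in by $K$ the density of $G$ increases by almost $K$ (Section \ref{sec:hide}). We therefore weight each edge by the local density of $G$ raised to a power $a>1$, which makes the second effect the stronger one. An edge that is hidden by faraway pieces is charged to an edge of lower rank. This gives a recurrence relation, which we derive and solve in Section \ref{sec:recurrence}.

Several ingredients come from earlier work. Passing from bounded multiplicity to a square function bound on projections goes back at least to Nazarov, Peres and Volberg \cite{npv}. Following the density of the good directions from scale to scale is central in \cite{dabrowski}. The covering iteration in Lemma \ref{lem:cover} is modelled on Federer's dimension reduction \cite{federer}. Our cubes are built as in Christ \cite{christ}, and the approximation by Lipschitz graphs is a standard corona argument in the manner of \cite{ds,ct}.

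\section{Definitions and basic properties}\label{sec:def}

\subsection{Notation}

In Sections \ref{sec:def}--\ref{sec:measure}, distances are taken in the maximum norm, and $B(x,r)$ is the closed ball in that norm. The Lebesgue measure of a set $H$ is $|H|$. We put
\[
\rho=\tfrac1{32},\qquad \ell_j=\rho^j,\qquad D=n(d-n).
\]
Points of $\R^d$ are written $p=(\bar p,\hat p)\in\R^n\times\R^{d-n}$. We identify $\R^D$ with the $n\times(d-n)$ matrices and set
\[
\pi_tp=\bar p+t\hat p,\qquad t\in T:=[0,\tau)^D.
\]
Here $\tau\le1/d$, so $|t\hat p|\le|\hat p|$ and $|\pi_tp|\le2|p|$.

Let $\cI_k$ be the partition of $T$ into half-open cubes of side $\tau\rho^k$, and let $I_k(t)\in\cI_k$ be the one containing $t$. For a Borel set $H\subset T$, define
\[
\omega_k(H,t)=\inf_{m\ge k}\frac{|H\cap I_m(t)|}{|I_m(t)|}.
\]
This is nondecreasing in both $k$ and $H$. Let $I\in\cI_k$ and $s=|H\cap I|/|I|$. Summing over the maximal subcubes of $I$ in which $H$ has density less than $s/2$, we get
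\begin{equation}\label{eq:density}
|\{t\in H\cap I:\omega_k(H,t)\ge s/2\}|\ge\tfrac12|H\cap I|.
\end{equation}

\subsection{Trees}

Let $\cT=\bigcup_{j\ge0}\cT_j$ be a finite rooted tree whose vertices, called \emph{cubes}, are finite unions of closed balls in $\R^d$. We require that the children of a cube are disjoint subsets of it. Each $Q\in\cT_j$ has a \emph{centre} $z_Q$ with $z_Q\in Q\subset B(z_Q,2\ell_j)$, and we write $\ell(Q)=\ell_j$. The root is $Q_0$. The ancestor of $Q$ in $\cT_m$ is $Q^{(m)}$, with the convention that $Q^{(m)}=Q_0$ for $m\le0$.

\begin{definition}
We call $\cT$ an \emph{$M$-tree} if it comes with a measure $\nu$ and with Borel sets $G(Q)\subset T$ that have the following properties, where $G:=G(Q_0)$.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} \textbf{Mass:} $M^{-1}\ell(Q)^n\le\nu(Q)\le M\ell(Q)^n$.
\item\label{T2} \textbf{Multiplicity:} For all $t$, $j$ and $x\in\R^n$, at most $M$ cubes $Q\in\cT_j$ satisfy $t\in G(Q)$ and $\pi_tz_Q\in B(x,\ell_j)$.
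\item\label{T3} \textbf{Monotonicity:} If $\ell(Q)<\ell(P)$ and $\dist(P,Q)\le\ell(P)$, then $G(Q)\subset G(P)$.
\item\label{T4} \textbf{Many directions:} $|G(Q)|\ge\frac34|G|>0$.
\end{enumerate}
\end{definition}

Fix an integer $A=A(M,d)\geq 1$ such that \ref{T2} implies the same statement with $1000\ell_j$ and $A$ in place of $\ell_j$ and $M$. We set
\[
b=2A+6,\qquad\Lambda=\rho^{-A-2},\qquad\tau=\rho^{b+1}/d.
\]
The choice of $\tau$ ensures that
\begin{equation}\label{eq:frozen}
|\pi_t(p-q)-\pi_s(p-q)|\le\ell_{j+1}
\qquad\text{if $s,t\in I\in\cI_{j-i}$ and $|p-q|\le\ell_{i-b}$.}
\end{equation}
A cube $Q\in\cT_j$ is \emph{steep} if there is $Q_1\in\cT_j$ with
\begin{equation}\label{eq:steep}
|\bar z_Q-\bar z_{Q_1}|\le5\ell_j,\qquad\Lambda\ell_j\le|z_Q-z_{Q_1}|\le65\Lambda\ell_j.
\end{equation}

\begin{proposition}[Few steep cubes]\label{prop:steep}
For every $M$-tree and every $a>1$,
\[
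\sum_{Q\text{ steep}}\ell(Q)^n\le C(M,d,a)\,|G|^{-a}.
\]
\end{proposition}

Until the end of Section \ref{sec:recurrence}, we fix an $M$-tree and $a>1$. Implied constants depend only on $M$, $d$ and $a$, unless a subscript says otherwise. All sets of parameters $t$ that appear below are Borel, because the cubes are finite unions of balls.

\subsection{Living cubes, cells and clusters}

Fix $t\in G$. The objects in this subsection depend on $t$, although we usually omit it from the notation. A cube $Q$ is \emph{living} if $t\in G(Q)$, and \emph{dead} otherwise. It is \emph{dying} if it is dead and its parent is living. Let $X_j=X_j(t)$ be the union of the living cubes in $\cT_j$. These sets decrease, and they are empty for large $j$. By \ref{T1} and \ref{T2},
\begin{align}
\nu\big(X_j\cap\pi_t^{-1}B(x,r)\big)&\lesssim r^n&&\text{for $r\ge\ell_j$},\label{eq:tube}\\
\sum_j\nu(X_j\setminus X_{j+L})&\lesssim L&&\text{for $L\ge1$}.\label{eq:loss}
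\end{align}
By \ref{T1}, any disjoint family of cubes contained in a cube $P$ satisfies $\sum\ell(Q)^n\lesssim\ell(P)^n$. In particular,
\begin{equation}\label{eq:dying}
\sum_{Q\text{ dying}}\ell(Q)^n\lesssim1.
\end{equation}

Let $\cJ_j$ be the standard partition of $\R^n$ into half-open cubes of side $\ell_j$, which we call \emph{cells} of generation $j$. The \emph{total measure} of a family of cells means $\sum|J|$, even if the cells overlap. For $J\in\cJ_j$ with centre $x_J$, put
\[
J[\lambda]=B(x_J,\lambda\ell_j),\qquad W(J)=X_j\cap\pi_t^{-1}(J[100]).
\]
The set $W(J)$ is covered by at most $A$ living cubes of $\cT_j$, and $W(J')\subset W(J)$ if $J'\subset J$.

An \emph{$i$-cluster} of a set $W\subset\R^d$ is a nonempty set $\cC\subset W$ with
\[
\diam\cC\le\ell_i,\qquad\dist(\cC,W\setminus\cC)\ge\ell_i.
\]
If $W'\subset W$ meets $\cC$, then $\cC\cap W'$ is an $i$-cluster of $W'$.

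\begin{lemma}\label{lem:cluster}
Let $W$ be covered by at most $A$ cubes of $\cT_j$, and let $p\in W$. Among any $A+1$ integers smaller than $j$, there is an $i$ such that $W$ misses $B(p,3\ell_i/2)\setminus B(p,\ell_i/2)$. In particular, $W\cap B(p,\ell_i/2)$ is an $i$-cluster of $W$.
\end{lemma}

\begin{proof}
The $A+1$ annuli are more than $4\ell_j$ apart, so each cube meets at most one of them.
\end{proof}

\subsection{Oscillation of projections}

For a Borel set $U\subset\R^d$ and $J\in\cJ_j$, let
\[
\osc(U,J)=\sup_\psi\frac1{|J|}\Big|\int_{U\cap X_j}\psi(\pi_tp)\,d\nu(p)\Big|,
\]
where $\psi$ ranges over the $\ell_j^{-1}$-Lipschitz functions supported in $J[40]$ with $\int\psi=0$.

\begin{lemma}\label{lem:osc}
Let $t\in G$, $P\in\cT_m$ and $\kappa>0$. The cells $J$ of generation at least $m$ with $\osc(P,J)>\kappa$ have total measure $\lesssim_\kappa\ell_m^n$.
\end{lemma}

\begin{proof}
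For $j\ge m$, let $\sigma_j$ be the image under $\pi_t$ of $\nu|_{P\cap X_j}$. Let $H_k$ be convolution with the Gaussian probability density of width $\ell_k$. By \eqref{eq:tube}, we have $H_k\sigma_j\lesssim1$ and $|\nabla H_k\sigma_j|\lesssim\ell_k^{-1}$ for $k\le j$. Given $L\ge1$, $J\in\cJ_j$ and $\psi$ as above, write
\begin{multline*}
\int\psi\,d\sigma_j=\int\psi\,d(\sigma_j-\sigma_{j+L})+\int\psi\,(H_{j+L}-H_{j-L})\sigma_{j+L}\\
+\int(\psi-H_{j+L}\psi)\,d\sigma_{j+L}+\int\psi\,H_{j-L}\sigma_{j+L}.
\end{multline*}
The third term is $O(\rho^L|J|)$ because $\psi$ is Lipschitz, and so is the fourth because $\int\psi=0$. Hence, for a suitable $L=L(\kappa)$, the inequality $\osc(P,J)>\kappa$ implies
\begin{equation}\label{eq:osc-alt}
|J|\lesssim_\kappa(\sigma_j-\sigma_{j+L})(J[40])+\int_{J[40]}|(H_{j+L}-H_{j-L})\sigma_{j+L}|^2.
\end{equation}

The cells of one generation with $\osc(P,J)>0$ have total measure $\lesssim\ell_m^n$, so we may assume $j\ge m+L$. The first terms in \eqref{eq:osc-alt} add up to $O(L\nu(P))$. For the second terms, put $e_j=\|H_j\sigma_j\|_2^2\lesssim\nu(P)$. By Plancherel's theorem and the bound $H_{j-L}\sigma_{j-L}\lesssim1$,
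\begin{align*}
\|(H_{j+L}-H_{j-L})\sigma_{j+L}\|_2^2
&\le\|H_{j+L}\sigma_{j+L}\|_2^2-\|H_{j-L}\sigma_{j+L}\|_2^2\\
&\le e_{j+L}-e_{j-L}+C(\sigma_{j-L}-\sigma_{j+L})(\R^n).
\end{align*}
The sum over $j\ge m+L$ telescopes to $O(L\nu(P))$.
\end{proof}

\section{Edges}\label{sec:edges}

Throughout this section $t\in G$ is fixed.

\begin{definition}
An \emph{edge} on a cell $J\in\cJ_j$ is a quadruple $(J,Q,i,\cC)$ such that:
\begin{enumerate}
\item $0\le i<j$, and $\cC$ is an $i$-cluster of $W(J)$;
\item $Q\in\cT_j$ is living and meets $\cC\cap\pi_t^{-1}(J[2])$;
\item $\pi_t(\cC\cap X_{j+1})$ misses $J'[2]$ for some child $J'\in\cJ_{j+1}$ of $J$.
\end{enumerate}
We call $i$ the \emph{index} of the edge. Its \emph{rank} is the largest number of points of $W(J)$ with mutual distances greater than $\ell_{i-A-3}$. Its \emph{weight} is
\[
\omega_{j-i}\big(G(Q^{(i-b)}),t\big)^a.
\]
\end{definition}

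The rank lies between $1$ and $A$, and the weight is at most $1$. Since $\diam Q\le4\ell_j<\ell_i$, every edge satisfies $\pi_tQ\subset J[10]$ and $Q\subset\cC$.

\subsection{Edges persist}

\begin{lemma}\label{lem:persist}
Let $0\le i<j$, $x\in\R^n$, $1\le\lambda\le50$ and $l\ge1$. Let $\cC$ be an $i$-cluster of $X_j\cap\pi_t^{-1}B(x,60\ell_j)$. Suppose that
\begin{enumerate}
\item $\cC$ contains a cube $Q\in\cT_j$ with $\pi_tQ\subset B(x,\lambda\ell_j)$ and $\nu(Q\cap X_{j+l+1})\ge\nu(Q)/2$;
\item $\pi_t(\cC\cap X_{j+1})$ misses a ball of radius $\ell_{j+1}$ contained in $B(x,\lambda\ell_j)$.
\end{enumerate}
Then there are cells $K\in\cJ_{j+l}$ of total measure $\gtrsim\rho^l\ell_j^n$, with centres in $B(x,(\lambda+1)\ell_j)$, each of which carries an edge with index $i$ and cluster $\cC\cap W(K)$.
\end{lemma}

\begin{proof}
Put $m=j+l+1$. The cells $K'\in\cJ_m$ that meet $B(x,\lambda\ell_j)$ form a rectangular array with $\approx\rho^{-l}$ cells along each side. Call $K'$ \emph{full} if $\pi_t(\cC\cap X_m)$ meets $K'[2]$, and \emph{empty} otherwise. By (1) and \eqref{eq:tube}, a proportion $\gtrsim1$ of the cells are full. By (2), a proportion $\gtrsim1$ are empty. The isoperimetric inequality in the array gives $\gtrsim\rho^{-l(n-1)}$ empty cells that have a full neighbour.

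Let $K$ be the parent of such a cell. Because of the full neighbour, $\pi_t(\cC\cap X_{j+l})$ meets $K[2]$. Also $K[100]\subset B(x,60\ell_j)$, so $\cC\cap W(K)$ is an $i$-cluster of $W(K)$. Thus $K$ carries an edge as required. These parents have total measure $\gtrsim\rho^{-l(n-1)}\ell_{j+l}^n=\rho^l\ell_j^n$.
\end{proof}

\subsection{Overlaps produce edges}

A \emph{pair of index $h$} over $J\in\cJ_j$, where $j>h+A+2$, consists of two points
\[
p_1,p_2\in X_j\cap\pi_t^{-1}(J[40])\qquad\text{with}\qquad\ell_{h+1}\le|p_1-p_2|<\ell_h.
\]
Necessarily $h\ge-1$. An edge $(K,P,i,\cC)$ \emph{descends} from this pair if the generation of $K$ is greater than $j$ and
\begin{equation}\label{eq:descend}
W(K)\subset W(J),\qquad h+2\le i\le h+A+2,\qquad\dist(P,p_1)\le2\ell_h.
\end{equation}

\begin{lemma}\label{lem:pairs}
For each $h$, let $\mathcal F_h$ be a family of disjoint cells, with a pair of index $h$ chosen over each. Let $\mathcal K$ be the family of cells that carry an edge descending from one of these pairs. Then
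\[
\sum_h\sum_{J\in\mathcal F_h}|J|\lesssim1+\sum_{K\in\mathcal K}|K|.
\]
\end{lemma}

\begin{proof}
Let $J_0\in\mathcal F_h$ have generation $j_0$. By Lemma \ref{lem:cluster}, the points $p_1,p_2$ lie in clusters $\cC_1,\cC_2$ of $W(J_0)$ with indices in $[h+2,h+A+2]$. For $x\in J_0$, take the largest $j\ge j_0$ such that both $\pi_t(\cC_1\cap X_j)$ and $\pi_t(\cC_2\cap X_j)$ meet $J[40]$, where $x\in J\in\cJ_j$. Call the cells $J$ obtained in this way \emph{final}. They cover $J_0$.

If $J$ is final for $h$, then $W(J)$ contains two points at distance $\approx\ell_h$. Since $W(J)$ is covered by $A$ sets of diameter at most $4\ell_j\le\ell_{h+2}$, a cell is final for only $O(1)$ values of $h$. So it is enough to bound the total measure of the final cells.

Let $J\in\cJ_j$ be final. For one of the two clusters, say $\cC$, the set $\pi_t(\cC\cap X_{j+1})$ misses $J'[40]$ for a child $J'$ of $J$. Also $\cC$ contains a living cube $Q\in\cT_j$ with $\pi_tQ\subset J[48]$. By \eqref{eq:loss}, the cells for which $\nu(Q\cap X_{j+2})<\nu(Q)/2$ have total measure $\lesssim1$. For any other final cell, apply Lemma \ref{lem:persist} to $\cC\cap X_j\cap\pi_t^{-1}(J[60])$, with $x=x_J$, $\lambda=50$ and $l=1$. This gives a cell $K\in\mathcal K\cap\cJ_{j+1}$ with centre in $J[51]$. Each $K$ arises from $O(1)$ cells $J$.
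\end{proof}

\subsection{Edges produce oscillation}

Given $L\ge1$ and $\kappa>0$, we call $J\in\cJ_j$ \emph{lossy} if
\[
\nu\big((X_j\setminus X_{j+L+1})\cap\pi_t^{-1}(J[300])\big)>\kappa|J|.
\]
By \eqref{eq:loss}, the lossy cells have total measure $\lesssim L/\kappa$.

\begin{lemma}\label{lem:shadow}
There is $c_0=c_0(M,d)>0$ such that the following hold when $\kappa\le c_0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $(J,Q,i,\cC)$ be an edge on a cell that is not lossy. If $Q\subset U$ and $U\cap W(J)\subset\cC$, then $\osc(U,J)>c_0$.
\item Let $x\in\R^n$ and $m\ge0$. Consider the cells of generation at least $m$, with centres in $B(x,300\ell_m)$, that are not lossy and carry an edge of index at most $m+b$. Their total measure is $\lesssim\ell_m^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use a small multiple of $\psi_1-\psi_2$ as a test function. Here $\psi_1\ge0$ is a bump on $J[40]$ equal to $1$ on $J[10]$, and $\psi_2\ge0$ is a bump on $J'[2]$ with the same integral. The first contributes at least $\nu(Q)\gtrsim|J|$. The second sees only $X_j\setminus X_{j+1}$, and so contributes $O(\kappa|J|)$.

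(b) The generations up to $m+b$ contribute $O(\ell_m^n)$. For a later generation, let $P=Q^{(m+b+1)}$, where $(J,Q,i,\cC)$ is the edge. Then $\diam P<\ell_i$, so $P\cap W(J)\subset\cC$, and $\osc(P,J)>c_0$ by (a). By \ref{T2} there are $O(1)$ possible cubes $P$. Now apply Lemma \ref{lem:osc}.
\end{proof}

\section{The directions in which an edge can be hidden}\label{sec:hide}

In this section we consider an edge after rescaling. For $R\ge1$, let $\cM_R$ be the set of measures $m$ on $\{(y,v)\in\R^n\times\R^{d-n}:|v|\le R\}$ such that
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} $m\{|y-y_0|<1\}\le R$ for every $y_0\in\R^n$;
\item\label{M2} $m\{|y|\le R,\ |v|\le1/4\}\ge1/R$;
\item\label{M3} $m\{|y|<1,\ |v|<1/2\}=0$.
\end{enumerate}
This set is compact in the vague topology. Let $\phi(x)=\exp(-x_1^2-\dots-x_n^2)$. For $s\in\R^D$, define
\[
u_m(x,s)=\int\phi\big(x-y-\tfrac\tau\rho sv\big)\,dm(y,v),
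\qquad
\Phi_m(s)=\sum_{k=1}^n\int_{B(0,1)}(\partial_{x_k}u_m(x,s))^2\,dx.
\]

\begin{lemma}\label{lem:hide}
Let $R\ge1$ and $0<q<1$. There are $L_0\ge1$ and $\kappa_0>0$ with the following property. For all $m\in\cM_R$ and $s_0\in[0,1]^D$, the set
\[
\{s\in[0,1)^D:\Phi_m(s-s_0)\le\kappa_0\}
\]
can be covered by disjoint $\rho$-adic cubes whose sides $r_k$ satisfy $\rho^{L_0}\le r_k\le\rho$ and $\sum_kr_k^{D-q}\le1/2$.
\end{lemma}

\begin{proof}
By \ref{M1}, the functions $u_m$ and $\Phi_m$ are real analytic, and $\Phi_m(s)$ is jointly continuous in $(m,s)$.

We first show that $\Phi_m$ is not identically zero. Otherwise $\nabla_xu_m\equiv0$. For a continuous function $\chi$, put
\[
u^\chi(x)=\int\phi(x-y)\chi(v)\,dm(y,v).
\]
Differentiate $\nabla_xu_m$ a total of $N$ times in the entries of $s$, and set $s=0$. We find that, for every monomial $\chi$ of degree $N$, all derivatives of $u^\chi$ of order $N+1$ vanish. So $u^\chi$ is a bounded polynomial, hence a constant. By the Weierstrass theorem, $u^\chi$ is constant for every continuous $\chi$. The Fourier transform of $\phi$ has no zeros, so the image of $\chi\,dm$ under $(y,v)\mapsto y$ is a multiple of Lebesgue measure. Take $\chi\ge0$ equal to $1$ on $\{|v|\le1/4\}$ and supported in $\{|v|<1/2\}$. The multiple is positive by \ref{M2} and zero by \ref{M3}, a contradiction.

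The zero set of a nonzero real analytic function lies in a countable union of smooth hypersurfaces, and so it is $\cH^{D-q}$-null. Hence, for each $(m,s_0)$, the zeros of $\Phi_m(\cdot-s_0)$ in $[0,1]^D$ have an open neighbourhood $O$ such that $O\cap[0,1)^D$ is covered by finitely many disjoint $\rho$-adic cubes with $\sum r_k^{D-q}\le1/2$. On $[0,1]^D\setminus O$ the function has a positive lower bound, and half of this bound holds for all nearby $(m,s_0)$. The lemma follows from the compactness of $\cM_R\times[0,1]^D$.
\end{proof}

\section{The upper bound in Proposition \ref{prop:steep}}\label{sec:recurrence}

\subsection{Reduction to a recurrence relation}

Let $w_k(J,t)$ be the largest weight of an edge of rank at most $k$ on $J$ in the direction $t$. We set $w_k(J,t)=0$ if there is no such edge. Define
\[
\cE_k=\int_G\sum_Jw_k(J,t)\,|J|\,dt,\qquad\cE=\cE_A.
\]
Then $\cE_0=0$, and $\cE<\infty$ because the tree is finite. Most of this section is devoted to the following estimate.

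\begin{proposition}\label{prop:recurrence}
For every $\eta>0$ there is $C_\eta=C(\eta,M,d,a)$ such that
\begin{equation}\label{eq:recurrence}
\cE_k\le\eta\,\cE+C_\eta\big(\cE_{k-1}+|G|\big)\qquad\text{for $k=1,\dots,A$.}
\end{equation}
\end{proposition}

The parameters $L$ and $\kappa$ in the definition of a lossy cell will be chosen in terms of $\eta$. We always assume that
\begin{equation}\label{eq:kappa}
\kappa\le\min\big(c_0,\ \rho^{(L+1)n}/(2M)\big).
\end{equation}
Note that $\cE_k$ does not depend on these parameters.

A \emph{box} is a triple $(Q,i,I)$ with $Q\in\cT_j$, $0\le i<j$ and $I\in\cI_{j-i}$. Its \emph{members} are the cubes $P\in\cT_j$ with
\[
|z_P-z_Q|\le\ell_{i-b+1},\qquad|\pi_{t_I}(z_P-z_Q)|\le200\ell_j,
\]
where $t_I$ is the centre of $I$. The box is \emph{thin} if
\[
|G(Q)\cap I|<\Big(1-\frac1{2A}\Big)\big|G(Q^{(i-b-1)})\cap I\big|.
\]

The box of an edge $(J,Q,i,\cC)$ in the direction $t$ is $(Q,i,I_{j-i}(t))$. By \eqref{eq:frozen}, all its members project into $J[300]$, and every cube of $\cT_j$ that meets $\pi_t^{-1}(J[100])\cap B(z_Q,2\ell_{i-b+2})$ is a member.

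Suppose that all members are living, so that there are at most $A$ of them. Apply Lemma \ref{lem:cluster} to their union and the point $z_Q$. Let $i_0$ be the smallest index in $[i-2A-4,\,i-A-4]$ that it provides, and let $U$ be the union of the members contained in $B(z_Q,\ell_{i_0}/2)$. Then $U$ depends only on the box, and $U\cap W(J)$ is an $i_0$-cluster of $W(J)$ that contains $\cC$.

The \emph{type} of the edge is the first of the following conditions that it satisfies.
\begin{enumerate}[label=(\Roman*)]
\item The cell $J$ is lossy.
\item Some member of the box is dead.
\item $\osc(U,J)>\kappa$.
\item $(P,i,I)$ is thin for some member $P$ of the box $(Q,i,I)$.
\item None of the above.
\end{enumerate}

We record two facts about edges of types IV and V. First, by \ref{T1} and \eqref{eq:kappa}, every member or descendant of a member $P$ of generation at most $j+L+1$ satisfies
\begin{equation}\label{eq:retain}
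\nu(P\cap X_{j+L+1})\ge\nu(P)/2.
\end{equation}
In particular, $P$ is living. Second, $U\cap W(J)\ne\cC$ by Lemma \ref{lem:shadow}(a). So there is a member $Q_1$ with
\begin{equation}\label{eq:partner}
\tfrac{15}{16}\ell_i\le|z_{Q_1}-z_Q|\le\ell_{i-b+1}.
\end{equation}

\subsection{Edges of types I, II and IV}

A thin box $(P,i,I)$ with $P\in\cT_m$ is \emph{marked} if the following two conditions hold.
\begin{itemize}
\item There is no thin box $(P^{(m')},i,I')$ with $i<m'<m$ and $I'\supset I$.
\item There is $P_1\in\cT_m$ with $\ell_i/3\le|z_P-z_{P_1}|\le\ell_{i-b}$ and $|\pi_s(z_P-z_{P_1})|\le500\ell_m$ for all $s\in I$.
\end{itemize}

\begin{lemma}\label{lem:marked}
We have $\sum_{(P,i,I)\textup{ marked}}\ell(P)^n\,|G(P)\cap I|\lesssim|G|$.
\end{lemma}

\begin{proof}
For a thin box,
\[
|G(P)\cap I|\le2A\,\big|I\cap G(P^{(i-b-1)})\setminus G(P)\big|.
\]
So it is enough to fix $s\in G$ and show that $\sum\ell(P)^n\lesssim1$, where the sum is over the marked boxes with $s\in I\cap G(P^{(i-b-1)})\setminus G(P)$.

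Take such a box, with $P\in\cT_m$ and $P_1$ as above. Let $k\in[1,m]$ be the first generation in which $P^{(k)}$ or $P_1^{(k)}$ is dead in the direction $s$. Assign the box to a dying cube $P^\dagger$ among these two. The cube $P^{(i-b-1)}$ is living, and therefore so is $P_1^{(i-b-2)}$, by \ref{T3}. Hence $i<k+b+2$.

Now fix $P^\dagger$. The cubes $P^{(k-1)}$ and $P_1^{(k-1)}$ are living, one of them is the parent of $P^\dagger$, and their centres project to within $O(\ell_{k-1})$ of each other. By \ref{T2} there are $O(1)$ choices for these two cubes. If $i\le k-2$, then the distance between their centres is $\approx\ell_i$. So there are also $O(1)$ choices for $i$. For fixed $i$ and $s$, the cubes $P$ are disjoint, by the first condition in the definition of a marked box. Thus the boxes assigned to $P^\dagger$ contribute $O(\ell(P^\dagger)^n)$. We conclude with \eqref{eq:dying}.
\end{proof}

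\begin{lemma}\label{lem:easy}
Let $N(t)$ be the total measure of the cells that carry an edge of type \textup{I}, \textup{II} or \textup{IV} in the direction $t$. Then $\int_GN(t)\,dt\lesssim_{L,\kappa}|G|$.
\end{lemma}

\begin{proof}
Type I contributes $O(L/\kappa)$ for each $t$.

Consider an edge $(J,Q,i,\cC)$ of type II, with a dead member $P$. By \ref{T3}, the cube $P^{(i-b)}$ is living. So the dying ancestor $P^{(m)}$ of $P$ satisfies $i-b<m\le j$. Moreover, $x_J$ is within $300\ell_m$ of $\pi_tz_{P^{(m)}}$. By Lemma \ref{lem:shadow}(b) and \eqref{eq:dying}, type II contributes $O(1)$ for each $t$.

Consider an edge of type IV, with $(P,i,I)$ thin. Let $m\in(i,j]$ be the first generation for which $(P^{(m)},i,I_{m-i}(t))$ is thin. By \eqref{eq:partner}, the centre of $Q$ or of $Q_1$ is at distance at least $\frac{15}{32}\ell_i$ from $z_P$. The ancestor of that cube in $\cT_m$, together with \eqref{eq:frozen}, shows that $(P^{(m)},i,I_{m-i}(t))$ is marked. Also $t\in G(P^{(m)})$, and $x_J$ is within $300\ell_m$ of $\pi_tz_{P^{(m)}}$. Apply Lemma \ref{lem:shadow}(b), integrate in $t$, and use Lemma \ref{lem:marked}.
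\end{proof}

\subsection{Edges of type III}

\begin{lemma}\label{lem:rank}
Let $t\in G$, $u>0$ and $1\le k\le A$. The cells that carry an edge of type \textup{III} with rank at most $k$ and weight greater than $u$ have total measure
\[
\lesssim_\kappa1+\sum_{K:\ w_{k-1}(K,t)>u}|K|.
\]
\end{lemma}

\begin{proof}
Choose one such edge $(J,Q,i,\cC)$ on each cell. By Lemma \ref{lem:osc}, we may discard the cells with $\osc(Q_0,J)>\kappa/2$. For the remaining cells, both of the sets
\[
U\cap W(J)\cap\pi_t^{-1}(J[40])\qquad\text{and}\qquad(W(J)\setminus U)\cap\pi_t^{-1}(J[40])
\]
are nonempty. Their distance is at least $\ell_{i_0}$. It therefore lies in $[\ell_{h+1},\ell_h)$ for some
\begin{equation}\label{eq:h}
h=h(J)\le i_0-1\le i-A-5.
\end{equation}
This gives a pair $p_1,p_2$ of index $h$ over $J$, with $p_1\in U$. Let $\mathcal F_h$ consist of the maximal cells with $h(J)=h$.

Let $J_0\in\mathcal F_h$ have generation $j_0$, and let $J\subset J_0$ be one of our cells with $h(J)=h$. A cube of $\cT_{j_0}$ has diameter less than $\ell_{h+1}$, so it meets at most one of the two sets displayed above. Hence $\osc(P,J)>\kappa/A$ for one of the at most $A$ cubes $P\in\cT_{j_0}$ that meet $W(J_0)$. By Lemma \ref{lem:osc}, these cells $J$ have total measure $\lesssim_\kappa|J_0|$.

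In view of Lemma \ref{lem:pairs}, it remains to check that an edge $(K,P,i',\cC')$ descending from the pair over $J$ has weight greater than $u$ and rank at most $k-1$.

By \eqref{eq:descend} and \eqref{eq:h}, we have $i'<i$ and $\dist(P,Q)\le3\ell_h\le\ell_{i'-b}$. So \ref{T3} gives $G(Q^{(i-b)})\subset G(P^{(i'-b)})$. Since $K$ is of a later generation than $J$, the monotonicity of $\omega$ shows that the new weight is at least the old one.

Next, suppose that the new rank is at least $k$. Since $W(K)\subset W(J)$ and $i'-A-3\le h-1$, the set $W(J)$ contains $k$ points with mutual distances greater than $\ell_{h-1}$. The old rank is at most $k$, so every point of $W(J)$ is within $\ell_{i-A-3}\le\ell_{h+2}$ of one of them. Then $|p_1-p_2|$ is at most $2\ell_{h+2}$ or at least $\ell_{h-1}-2\ell_{h+2}$. This is impossible for a pair of index $h$.
\end{proof}

\subsection{Edges of type V}

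Fix $q$ with $1/a<q<1$. For a box $(Q,i,I)$ with $Q\in\cT_j$, let $Z$ be the set of $t\in I$ for which it is the box of an edge of type V. We call the box \emph{active} if $Z\neq\emptyset$. In that case put
\[
S=I\cap\bigcap_{P\text{ member}}G(P),
\]
so that $Z\subset S$. By \ref{T3}, each member $P$ satisfies $G(P)\subset G(Q^{(i-b)})\subset G(P^{(i-b-1)})$. There are at most $A$ members, and none of the boxes $(P,i,I)$ is thin. Therefore
\begin{equation}\label{eq:S}
|S|\ge\tfrac12\big|G(Q^{(i-b)})\cap I\big|.
\end{equation}

We first show that $Z$ is small.

\begin{lemma}\label{lem:cover}
Given $\eta>0$, we can choose $L$ and $\kappa$, subject to \eqref{eq:kappa}, so that the following holds. For every active box, $Z$ is covered by disjoint cubes $I'\subset I$ such that
\[
I'\in\cI_{j-i+l(I')},\qquad1\le l(I')\le L,\qquad\sum_{I'}\rho^{l(I')(D-q)}\le\eta^2.
\]
\end{lemma}

\begin{proof}
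Let $1\le l\le L$, let $I'\in\cI_{j-i+l}$, and suppose that $t_0\in Z\cap I'$. Let $(J,Q,i,\cC)$ be a corresponding edge in the direction $t_0$. By \eqref{eq:retain} and Lemma \ref{lem:persist} with $\lambda=10$, there is an edge $(K,P,i,\cC\cap W(K))$ in the direction $t_0$, with $K\in\cJ_{j+l}$ and $x_K\in J[11]$. Let $K'$ be the child of $K$ from the definition of an edge, and put $r=\ell_{j+l+1}$. Let $m$ be the image of the restriction of $r^{-n}\nu$ to $U\cap X_{j+L+1}(t_0)$ under the map
\[
p\mapsto(y,v)=\Big(\frac{\pi_{t_0}p-x_{K'}}r,\ \frac{\hat p-\hat z_P}{\ell_i}\Big).
\]

We claim that $m\in\cM_R$ for some $R=R(M,d)$. On the support of $m$ we have $|v|\le\rho^{-b}$. Property \ref{M1} follows from \eqref{eq:tube}. Property \ref{M2} follows from $P\subset\cC\subset U$ and \eqref{eq:retain}. For \ref{M3}, note that a point of $X_{j+L+1}(t_0)$ with $|y|<1$ and $|v|<1/2$ lies in $W(K)$, at distance less than $\ell_i$ from $z_P$. So it belongs to $\cC\cap W(K)\cap X_{j+l+1}$ and projects into $K'[2]$, which is impossible.

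Parametrize $I'$ by $s\in[0,1)^D$, so that $t-t_0=\tau\rho^{j-i+l}(s-s_0)$. For $|x|\le1$, we have
\begin{equation}\label{eq:grad}
\partial_{x_k}u_m(x,s-s_0)=r^{-n}\int_{U\cap X_{j+L+1}(t_0)}(\partial_k\phi)\Big(\frac{x'-\pi_tp}r\Big)\,d\nu(p),
\end{equation}
where $x'=x_{K'}+(t-t_0)\hat z_P+rx$. By \eqref{eq:frozen}, $|x'-\pi_tz_Q|\le23\ell_j$.

Now let $t\in Z\cap I'$, and let $J_t$ be the cell of a corresponding edge. Then $x'\in J_t[33]$. Multiply the integrand in \eqref{eq:grad} by $\chi((x'-\pi_tp)/\ell_j)$, where $\chi$ is an even smooth cutoff supported in $B(0,1)$ and equal to $1$ on $B(0,1/2)$. By \ref{M1} and the decay of $\phi$, this changes \eqref{eq:grad} by $O(\rho^l)$. Next, enlarge the domain of integration to $U$. Since $J$ is not lossy in the direction $t_0$, this costs $O_L(\kappa)$. The resulting test function is odd about $x'$ and supported in $J_t[40]$. In the direction $t$ we have $U\subset X_j(t)$ and $\osc(U,J_t)\le\kappa$, so the remaining integral is $O_L(\kappa)$. Altogether,
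\[
\Phi_m(s-s_0)^{1/2}\le C\rho^l+C_L\kappa\qquad\text{for all $t\in Z\cap I'$.}
\]

Let $L_0$ and $\kappa_0$ be given by Lemma \ref{lem:hide}. Choose $l_0\ge1$ with $C\rho^{l_0}\le\kappa_0^{1/2}/2$. Choose $N$ with $\rho^{-l_0D}2^{-N}\le\eta^2$, and put $L=l_0+NL_0$. Finally, choose $\kappa$ satisfying \eqref{eq:kappa} and $C_L\kappa\le\kappa_0^{1/2}/2$.

Start from the cover of $I$ by its subcubes in $\cI_{j-i+l_0}$. At each step, discard the cubes that miss $Z$, and replace every other cube $I'$ by the cover of $Z\cap I'$ from Lemma \ref{lem:hide}. A step at least halves $\sum\rho^{l(I')(D-q)}$, and it increases $l(I')$ by at most $L_0$. After $N$ steps we have the required cover.
\end{proof}

Next we show that an active box contributes to $\cE$ in all the directions of $S$, and not only in those of $Z$.

\begin{lemma}\label{lem:lower}
For $1\le l\le L$,
\[
\sum_{(Q,i,I)\textup{ active}}\rho^l\ell(Q)^n\int_S\omega_{j-i+l}(S,t)^a\,dt\lesssim\cE+L|G|.
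\]
The implied constant does not depend on $l$, $L$ or $\kappa$.
\end{lemma}

\begin{proof}
Fix an active box. Let $(J,Q,i,\cC)$ be a corresponding edge in a direction $t_0\in Z$. For $t\in S$, put
\[
x=x_J+(t-t_0)\hat z_Q,\qquad W=X_j(t)\cap\pi_t^{-1}B(x,60\ell_j).
\]
By \eqref{eq:frozen}, the vectors $\pi_tp-x$ and $\pi_{t_0}p-x_J$ differ by at most $\ell_{j+1}$ when $|p-z_Q|\le2\ell_i$. In particular, $\pi_tQ\subset B(x,11\ell_j)$ and $Q\subset\cC\cap W$.

The set $\cC\cap W$ is an $i$-cluster of $W$. Indeed, a point of $W$ at distance less than $\ell_i$ from $\cC$ is mapped by $\pi_{t_0}$ into $J[61]$. It lies in a member of the box, hence in $X_j(t_0)$, and therefore in $\cC$. Moreover, all children of members are living in the direction $t_0$, by \eqref{eq:retain}. So $\cC\cap X_{j+1}(t)\subset\cC\cap X_{j+1}(t_0)$, and $\pi_t(\cC\cap X_{j+1}(t))$ misses a ball of radius $\ell_{j+1}$ in $B(x,\ell_j)$.

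Suppose that $\nu(Q\cap X_{j+L+1}(t))\ge\nu(Q)/2$. Lemma \ref{lem:persist} then gives cells $K\in\cJ_{j+l}$ of total measure $\gtrsim\rho^l\ell_j^n$, within $O(\ell_j)$ of $\pi_tz_Q$, that carry edges $(K,P,i,\cC')$ in the direction $t$. Each such $P$ lies in a member of the box, so $S\subset G(P^{(i-b)})$. Thus $w_A(K,t)\ge\omega_{j-i+l}(S,t)^a$. Whether or not the supposition holds, we obtain
\begin{equation}\label{eq:lower}
\rho^l\ell_j^n\,\omega_{j-i+l}(S,t)^a\lesssim\nu\big(Q\setminus X_{j+L+1}(t)\big)+\sum_{\substack{K\in\cJ_{j+l}\\|x_K-\pi_tz_Q|\le30\ell_j}}w_A(K,t)\,|K|.
\end{equation}

Fix $t$, and sum \eqref{eq:lower} over the active boxes with $t\in S$. In such a box, both $Q$ and the cube $Q_1$ from \eqref{eq:partner} are living in the direction $t$. Given $Q$, there are at most $A$ choices for $Q_1$, and hence $O(1)$ choices for $i$. Also, each cell $K$ appears for $O(1)$ cubes $Q$. By \eqref{eq:loss}, the sum is $\lesssim L+\sum_Kw_A(K,t)|K|$. Now integrate over $G$.
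\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:recurrence}]
Let $0<\eta<1$, and choose $L$ and $\kappa$ by Lemma \ref{lem:cover}. We bound $w_k(J,t)$ by the sum, over the five types, of the largest weight of an edge of that type and of rank at most $k$. Types I, II and IV contribute $O_\eta(|G|)$ to $\cE_k$, by Lemma \ref{lem:easy}. Type III contributes $O_\eta(\cE_{k-1}+|G|)$, as we see by integrating Lemma \ref{lem:rank} over $u\in(0,1)$ and $t\in G$.

For given $t$ and $Q$, there are $O(1)$ cells that carry an edge with the cube $Q$. So by \eqref{eq:S}, the contribution of type V is at most a constant times
\begin{equation}\label{eq:V}
\sum_{(Q,i,I)\text{ active}}\ell(Q)^n\,|Z|\,s^a,\qquad\text{where }s=\frac{|S|}{|I|}.
\end{equation}
Let $I'$ be a cube in the cover of $Z$. Write $l=l(I')$ and $s'=|S\cap I'|/|I'|$. Considering separately the cases $s'\le\eta^{-1}\rho^{-lq}s$ and $s<\eta\rho^{lq}s'$, we get
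\[
|S\cap I'|\,s^a\le\eta^{-1}\rho^{l(D-q)}\,|S|\,s^a+\eta\,\rho^{lqa}\,|S\cap I'|\,(s')^a.
\]
By \eqref{eq:density} and the monotonicity of $\omega$,
\[
|S|\,s^a\lesssim\int_S\omega_{j-i+1}(S,t)^a\,dt,
\qquad
|S\cap I'|\,(s')^a\lesssim\int_{S\cap I'}\omega_{j-i+l}(S,t)^a\,dt.
\]
Summing over $I'$ and using $\sum\rho^{l(I')(D-q)}\le\eta^2$ gives
\[
|Z|\,s^a\lesssim\eta\sum_{l=1}^L\rho^{lqa}\int_S\omega_{j-i+l}(S,t)^a\,dt.
\]
By Lemma \ref{lem:lower}, and since $qa>1$, the sum \eqref{eq:V} is
\[
\lesssim\eta\sum_{l=1}^L\rho^{l(qa-1)}\big(\cE+L|G|\big)\lesssim\eta\,\cE+L|G|.
\]
The implied constants here do not depend on $\eta$. After renaming $\eta$, we obtain \eqref{eq:recurrence}.
\end{proof}

\subsection{Solving the recurrence relation}

\begin{lemma}\label{lem:solve}
We have $\cE\lesssim|G|$.
\end{lemma}

\begin{proof}
We show by induction on $k$ that for every $\eta>0$ there is a constant $C_{k,\eta}$, independent of the tree, with
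\[
\cE_k\le\eta\,\cE+C_{k,\eta}|G|.
\]
This is trivial for $k=0$. For the inductive step, use \eqref{eq:recurrence} with $\eta/2$, and then the inductive hypothesis with $\eta/(2C_{\eta/2})$. Finally, take $k=A$ and $\eta=1/2$, and recall that $\cE_A=\cE<\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:steep}]
Let $Q\in\cT_j$ be steep, with $Q_1$ as in \eqref{eq:steep}. By \ref{T4}, $|G(Q)\cap G(Q_1)|\ge|G|/2$. By \eqref{eq:density}, there is a set $H_Q\subset G(Q)\cap G(Q_1)$ with $|H_Q|\ge|G|/4$ on which $\omega_0(G(Q),t)\ge|G|/4$.

Let $t\in H_Q$. By the choice of $\tau$, we have $|\pi_t(z_Q-z_{Q_1})|\le6\ell_j$. So $z_Q,z_{Q_1}$ is a pair over the cell of $\cJ_j$ that contains $\pi_tz_Q$, and its index $h$ satisfies $A+2<j-h\le A+5$. If an edge $(K,P,i,\cC)$ descends from this pair, then $G(Q)\subset G(P^{(i-b)})$ by \eqref{eq:descend} and \ref{T3}. So its weight is at least $(|G|/4)^a$.

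Fix $t$. Each cell arises in this way from at most $A$ cubes $Q$. For fixed $h$ and $j-h$, the cells are disjoint. Lemma \ref{lem:pairs} therefore gives
\[
\sum_{Q\text{ steep}:\ t\in H_Q}\ell(Q)^n\lesssim1+|G|^{-a}\sum_Kw_A(K,t)\,|K|.
\]
Integrating over $G$ and using Lemma \ref{lem:solve}, we get
\[
|G|\sum_{Q\text{ steep}}\ell(Q)^n\lesssim|G|+|G|^{-a}\cE\lesssim|G|^{1-a}.\qedhere
\]
\end{proof}

\section{From trees to the square function estimate}\label{sec:measure}

Here we prove Theorem \ref{thm:beta}. Put $a=1+\epsilon/2$. Implied constants now depend on $d$, $\alpha$ and $\epsilon$.

\subsection{The measure}

For $t\in[0,1/d]^D$, let $V_t=(\ker\pi_t)^\perp$. Then $\pi_t$ is the composition of $\proj_{V_t}$ with a uniformly bi-Lipschitz linear map. For a measure $\lambda$ on $E$, define
\[
F(\lambda)=\{p\in E:\lambda(B(p,r))\ge c_1r^n\text{ for all }0<r\le1\},
\]
where $c_1=c_1(d,\alpha)>0$ is small.

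\begin{lemma}\label{lem:section}
If $V_t\in G_\alpha(E)$, then there is a measure $\lambda$ on $E$ with
\begin{equation}\label{eq:lambda}
(\pi_t)_\#\lambda\le\cL^n\qquad\text{and}\qquad\lambda(F(\lambda))\ge c_1.
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be as in the definition of $G_\alpha(E)$. Let $\lambda$ be the image of $\cL^n|_{\pi_tF}$ under a Borel right inverse $\pi_tF\to F$ of $\pi_t$. Its mass is at least $c(d)\alpha$. By the $5r$-covering theorem, $F\setminus F(\lambda)$ is covered by balls $B(p_k,r_k)$ with $p_k\in F$, $r_k\le1$ and $\lambda(B(p_k,r_k))<c_1r_k^n$, such that the balls $B(p_k,r_k/5)$ are disjoint. Hence $\lambda(F\setminus F(\lambda))\le5^nc_1/\alpha$, and the lemma follows for small $c_1$.
\end{proof}

The constant $M$ in Lemma \ref{lem:tree} below depends only on $c_1$ and $d$. It determines $\tau$, and hence $T$. Finitely many rotated copies of $\{V_t:t\in T\}$ cover the Grassmannian. So after rotating $E$, we may assume that
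\[
G:=\{t\in T:V_t\in G_\alpha(E)\}\qquad\text{satisfies}\qquad|G|\gtrsim|G_\alpha(E)|.
\]
The relation $p\in F(\lambda)$ is closed, and so the pairs $(t,\lambda)$ satisfying \eqref{eq:lambda} form a compact set. A compact relation has a Borel selection (see \cite[Theorem 18.18]{kechris}). We can therefore choose measures $\lambda_t$, $t\in G$, that satisfy \eqref{eq:lambda} and depend on $t$ in a Borel way. Define
\[
F_t=F(\lambda_t),\qquad\mu=\int_G\lambda_t|_{F_t}\,dt,\qquad G(p,r)=\{t\in G:F_t\cap B(p,r)\ne\emptyset\}.
\]
By \eqref{eq:lambda}, we have $\lambda_t(B(p,r))\le(4r)^n$. Consequently,
\begin{equation}\label{eq:mu}
\mu(E)\approx|G|,\qquad\mu(B(p,r))\lesssim|G(p,r)|\,r^n.
\end{equation}

\subsection{The trees}

Fix $0<\delta\le|G|$ and an integer $N\ge0$. For $0\le j\le N$, let
\[
Y_j=\{p\in E:|G(p,\ell_j/20)|>3\delta/4\},
\]
and let $Z_j$ be a maximal subset of $Y_j$ with mutual distances greater than $\ell_j$. The parent of $z\in Z_{j+1}$ is a nearest point of $Z_j$. It is within $\ell_j$ of $z$, because $Y_{j+1}\subset Y_j$.

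For $z\in Z_j$, let $Q$ be the union of the balls $B(z',\ell_k/10)$, where $z'\in Z_k$ runs over $z$ and its descendants. We put
\[
z_Q=z,\qquad\ell(Q)=\ell_j,\qquad G(Q)=G(z,10\ell_j).
\]
Then $Q\subset B(z,2\ell_j)$.

Cubes of the same generation are disjoint. Indeed, the balls around distinct points of $Z_k$ are disjoint. Suppose that the ball around $z'\in Z_k$ meets the ball around $z''\in Z_m$, where $m>k$. Then the ancestor of $z''$ in $Z_{k+1}$ is within $\ell_k/4$ of $z'$, so its parent is $z'$.

A \emph{top} is a cube $R$ with $|G(R)|\le\delta$ that has no proper ancestor with this property.

\begin{lemma}\label{lem:tree}
A top $R$ together with its descendants, rescaled by $\ell(R)^{-1}$, forms an $M$-tree with $M=M(c_1,d)$ and $|G(R)|\approx\delta$. Moreover,
\begin{equation}\label{eq:tops}
\sum_{R\textup{ top}}\delta\,\ell(R)^n\lesssim|G|.
\end{equation}
\end{lemma}

\begin{proof}
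Take $\nu=\delta^{-1}\int_{G(R)}\lambda_t\,dt$. If $t\in G(z_Q,\ell(Q)/20)$, then $\lambda_t(Q)\ge c_1(\ell(Q)/20)^n$. These $t$ form a subset of $G(Q)$ of measure greater than $3\delta/4$. This gives \ref{T4} and the lower bound in \ref{T1}. It also gives \eqref{eq:tops}, since the tops are disjoint and $\int_G\lambda_t(E)\,dt\lesssim|G|$. The upper bound in \ref{T1} follows from the growth of $\lambda_t$.

Under the hypothesis of \ref{T3}, we have $B(z_Q,10\ell(Q))\subset B(z_P,10\ell(P))$, which proves \ref{T3}.

Finally, if $t\in G(Q)$, then $\lambda_t(B(z_Q,11\ell(Q)))\ge c_1\ell(Q)^n$. In each generation these balls have bounded overlap. Since $(\pi_t)_\#\lambda_t\le\cL^n$, we get \ref{T2}.
\end{proof}

For a cube $Q$, let $B_Q=B(z_Q,2\ell(Q))$ and
\[
e(Q)=\inf_\Pi\int_{B_Q}\Big(\frac{\dist(p,\Pi)}{\ell(Q)}\Big)^2d\mu(p),
\]
where $\Pi$ ranges over the affine $n$-planes. We will use Dorronsoro's theorem \cite{dorronsoro} in the following form. Let $f$ be a Lipschitz map on $\R^n$, and let $\Omega(x,r)=\inf_gr^{-n-1}\int_{B(x,r)}|f-g|$, where $g$ ranges over the affine maps. Then
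\begin{equation}\label{eq:dorronsoro}
\int_{B(x_0,r_0)}\int_0^{r_0}\Omega(x,r)^2\,\frac{dr}r\,dx\lesssim\operatorname{Lip}(f)^2\,r_0^n.
\end{equation}

\begin{lemma}\label{lem:corona}
If $\cT$ is the tree below a top $R$, then $\sum_{Q\in\cT}e(Q)\lesssim\delta^{1-a}\ell(R)^n$.
\end{lemma}

\begin{proof}
By \eqref{eq:mu}, $\mu(B(z_Q,10\ell(Q)))\lesssim\delta\,\ell(Q)^n$ for all $Q\in\cT$. In particular, $e(Q)\lesssim\delta\,\ell(Q)^n$. So Proposition \ref{prop:steep} takes care of the steep cubes. Removing them splits $\cT$ into subtrees, each rooted at $R$ or at a child of a steep cube. By Proposition \ref{prop:steep} again, it is enough to show that
\begin{equation}\label{eq:subtree}
\sum_{Q\in\cS}e(Q)\lesssim\delta\,\ell(P)^n
\end{equation}
for each such subtree $\cS$, where $P$ is its root.

We claim that for all $Q_1,Q_2\in\cS$,
\begin{equation}\label{eq:cone}
|z_{Q_1}-z_{Q_2}|\le64\Lambda\max\big(|\bar z_{Q_1}-\bar z_{Q_2}|,\ \ell(Q_1),\ \ell(Q_2)\big).
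\end{equation}
If not, choose $m$ with $2\Lambda\ell_m<|z_{Q_1}-z_{Q_2}|\le64\Lambda\ell_m$. Then $\ell_m$ is greater than the maximum in \eqref{eq:cone} and smaller than $\ell(P)$. The ancestors of $Q_1$ and $Q_2$ of size $\ell_m$ belong to $\cS$ and satisfy \eqref{eq:steep}, a contradiction.

Define $f:\R^n\to\R^{d-n}$, one coordinate at a time, by
\[
f^k(x)=\min_{Q\in\cS}\big(\hat z_Q^{\,k}+64\Lambda|x-\bar z_Q|+64\Lambda\ell(Q)\big).
\]
This map is $64\Lambda$-Lipschitz. By \eqref{eq:cone}, $|f(\bar z_Q)-\hat z_Q|\lesssim\ell(Q)$ for $Q\in\cS$. Also by \eqref{eq:cone}, the balls $B(\bar z_Q,\ell(Q))$ of one generation of $\cS$ have bounded overlap. Writing $\Omega(Q)=\Omega(\bar z_Q,3\ell(Q))$, we get from \eqref{eq:dorronsoro} that
\begin{equation}\label{eq:Omega}
\sum_{Q\in\cS}\Omega(Q)^2\ell(Q)^n\lesssim\ell(P)^n.
\end{equation}

Let $f_k(x)$ be the mean of $f$ over $B(x,\ell_k)$. Let $g_Q$ be a best affine map for $\Omega(Q)$, and let $\Pi_Q$ be its graph. Fix $p\in\bigcup_{Q\in\cS}B_Q$. Choose a cube of $\cS$ of the smallest size $\ell_m$ whose ball contains $p$, and let $Q_k$ be its ancestor of size $\ell_k$. Then $p\in B_{Q_k}$. Means over balls reproduce affine maps, so for every $Q\in\cS$ of size $\ell_j$ with $p\in B_Q$,
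\begin{align*}
\dist(p,\Pi_Q)&\le|\hat p-f_m(\bar p)|+\sum_{k=j}^{m-1}|f_{k+1}(\bar p)-f_k(\bar p)|+|f_j(\bar p)-g_Q(\bar p)|\\
&\lesssim\ell_m+\sum_{k=j}^{m-1}\ell_k\Omega(Q_k)+\ell_j\Omega(Q).
\end{align*}
In each generation, $p$ lies in $O(1)$ of the balls $B_Q$. By the Cauchy--Schwarz inequality,
\[
\sum_{Q\in\cS:\ p\in B_Q}\Big(\frac{\dist(p,\Pi_Q)}{\ell(Q)}\Big)^2\lesssim1+\sum_{Q\in\cS:\ p\in B_Q}\Omega(Q)^2.
\]
Integrating with respect to $\mu$ and using \eqref{eq:Omega} gives \eqref{eq:subtree}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:beta}}

It suffices to work with balls in the maximum norm. Put $r_j=\ell_j/20$ and $f_j(p)=\beta_\mu(p,r_j)^2\theta_\mu(p,r_j)^\epsilon$. By \eqref{eq:mu},
\[
\int\!\!\int_0^\infty\beta_\mu(p,r)^2\,\theta_\mu(p,r)^\epsilon\,\frac{dr}r\,d\mu(p)\lesssim|G|^{2+\epsilon}+\sum_{j\ge0}\int f_j\,d\mu.
\]
We estimate the sum over $j\le N$, uniformly in $N$. Let $\delta=(3/4)^k|G|$ with $k\ge0$, and consider the pairs $(p,j)$ such that
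\begin{equation}\label{eq:level}
3\delta/4<|G(p,r_j)|\le\delta.
\end{equation}
Every pair with $f_j(p)\ne0$ satisfies \eqref{eq:level} for exactly one $\delta$.

For fixed $p$ and $\delta$, the indices $j$ in \eqref{eq:level} form an interval. The first three of them contribute $O(\delta^{1+\epsilon}|G|)$ after integration in $p$. For a later index, we have $|G(p,1000\ell_j)|\le\delta$. Since $p\in Y_j$, there is a cube $Q$ of size $\ell_j$ with $|p-z_Q|\le\ell_j$. Then $|G(Q)|\le\delta$, so $Q$ belongs to the tree below a top. Moreover,
\[
f_j(p)\lesssim\delta^\epsilon\ell_j^{-n}e(Q),\qquad\mu(B_Q)\lesssim\delta\,\ell_j^n.
\]
By Lemma \ref{lem:corona} and \eqref{eq:tops}, these pairs contribute at most a constant times
\[
\delta^{1+\epsilon}\sum_{R\text{ top}}\delta^{1-a}\ell(R)^n\lesssim\delta^{1+\epsilon-a}|G|=\delta^{\epsilon/2}|G|.
\]
Summing over $\delta$, we obtain
\[
\int\!\!\int_0^\infty\beta_\mu(p,r)^2\,\theta_\mu(p,r)^\epsilon\,\frac{dr}r\,d\mu(p)\lesssim|G|^{1+\epsilon/2}.
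\]
The left side is homogeneous of degree $2+\epsilon$ in $\mu$. By \eqref{eq:mu}, a small constant multiple $\sigma$ of $\mu/|G|$ has $\sigma(E)\gtrsim1$ and $\theta_\sigma\le1$. For this measure the left side is $\lesssim|G|^{-1-\epsilon/2}$, which proves \eqref{eq:beta}.\qed

\section{Estimate of capacity}\label{sec:capacity}

\subsection{Proof of the main theorem}

We use two known results. The first is due to Girela-Sarri\'on \cite{girela}, and in the plane to Azzam and Tolsa \cite{at}.

\begin{theorem}\label{thm:girela}
Let $\sigma$ be a finite measure on $\R^d$ with $\theta_\sigma\le1$. Suppose that for every ball $B$, of radius $r(B)$,
\[
\int_B\int_0^{r(B)}\beta_\sigma(p,r)^2\,\theta_\sigma(p,r)\,\frac{dr}r\,d\sigma(p)\le C_0\,\sigma(B).
\]
Then the truncations of the $n$-dimensional Riesz transform are uniformly bounded on $L^2(\sigma)$, with a bound that depends only on $d$ and $C_0$.
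\end{theorem}

The second is part of the description of $\Gamma_{d,n}$ by Volberg \cite{volberg} and Prat \cite{prat}; see also \cite[Section 2]{ct}.

\begin{theorem}\label{thm:prat}
Let $\sigma$ be a measure on a compact set $E\subset\R^d$ with $\theta_\sigma\le1$. Suppose that the truncations of the $n$-dimensional Riesz transform have norm at most $1$ on $L^2(\sigma)$. Then $\Gamma_{d,n}(E)\ge c(d)\,\sigma(E)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $|G_\alpha(E)|>0$. Let $K=|G_\alpha(E)|^{-1-\epsilon}\ge1$, and let $\sigma$ be given by Theorem \ref{thm:beta}. By Chebyshev's inequality, and since $\theta_\sigma\le\theta_\sigma^\epsilon$, there is a set $E_0$ with $\sigma(E_0)\gtrsim1$ on which
\[
\int_0^\infty\beta_\sigma(p,r)^2\,\theta_\sigma(p,r)\,\frac{dr}r\lesssim K.
\]
The measure $K^{-1/2}\sigma|_{E_0}$ satisfies the hypotheses of Theorem \ref{thm:girela} with $C_0\lesssim1$. So a small constant multiple of it satisfies the hypotheses of Theorem \ref{thm:prat}. Hence
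\[
\Gamma_{d,n}(E)\gtrsim K^{-1/2}\ge|G_\alpha(E)|^{1/2+\epsilon}.\qedhere
\]
\end{proof}

\subsection{Two examples}\label{sec:examples}

\begin{remark}[The exponent $1/2$ is sharp]
We use the directions near a tiling direction of the four corner Cantor set, as Bateman and Volberg did in \cite{bv}. Let $K_N\subset[0,1]^2$ be the $N$th generation, which consists of $4^N$ squares of side $4^{-N}$. Under $(x,y)\mapsto x+y/2$, the images of these squares tile $[0,3/2]$. Let $F$ be the union of their diagonals of slope $1$. It is Ahlfors regular uniformly in $N$, so $\cP(F)\lesssim1$.

Order the diagonals by their images, and join consecutive ones by segments parallel to the line $x+y/2=0$. For each $k<N$, exactly $3\cdot4^k$ consecutive pairs have their last common ancestor in generation $k$. So the added segments have total length $\lesssim N$. If we turn the direction of projection by a small angle $s$, the projection of the whole curve has length $\gtrsim1$, while that of the added segments has length $\lesssim|s|N$.

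Thus, after moving $K_N$ into the unit ball, we have $|G_\alpha(K_N)|\gtrsim1/N$ for an absolute $\alpha>0$. On the other hand, $\Gamma_{2,1}(K_N)\le\gamma(K_N)\approx N^{-1/2}$ by \cite{mtv}.
\end{remark}

\begin{remark}[The hypothesis does not produce a rectifiable piece]
Let $C$ be the middle thirds Cantor set. Then $E=C\times C$ is purely unrectifiable. Let $1/3<t<1$, and consider $(x,y)\mapsto x+ty$. The images of the four squares of the first generation cover $[0,1+t]$, and consecutive images overlap in intervals of length at least some $\kappa>0$.

Any subinterval of $[0,1+t]$ of length at least $\kappa$ can be split into pieces of length at least $\kappa/2$ that lie in the images of distinct squares. To do this, cut at the midpoints of the overlaps, and merge a short end piece with its neighbour. Iterating, we select squares of each generation $j$, each with its own interval of length $\approx3^{-j}$. The limit set $F_t\subset E$ is Ahlfors $1$-regular, and its image is $[0,1+t]$.

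So $E$ satisfies the hypothesis of Theorem \ref{thm:qual}, although every $F_t$ has zero Favard length.
\end{remark}

\end{document}
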